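# Almost everywhere boundary regularity for convex $(p,q)$-growth functionals with arbitrary Hölder exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular boundary points of a relaxed minimiser of a convex vectorial functional with $(p,q)$-growth form a set of Hausdorff dimension strictly less than $n-1$. The integrand need not be radial, the Dirichlet or Neumann data may be inhomogeneous, and the Hölder exponent $\alpha$ of the coefficients is restricted only by $q/p<1+\alpha/n$. For small $\alpha$ this is new even when $p=q=2$. The same proof treats integrands $F(x,u,Du)$ with $p$-growth and systems $\operatorname{div}\mathcal A(x,u,Du)=0$ with quadratic structure, in every dimension and for every $\alpha>0$.

## 1. Results

Let $n\ge2$, $m\ge1$, $0<\alpha<1$, $1<p\le q$, and write $\langle z\rangle=(1+|z|^2)^{1/2}$. The case $\alpha=1$ follows by lowering $\alpha$, since all restrictions below are strict inequalities. Let $\Omega\subset\mathbb R^n$ be a bounded $C^{1,\alpha}$ domain, and take $\mathbb R^m$-valued data
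$$f\in L^{n/(1-\alpha)}(\Omega),\qquad g_D\in C^{1,\alpha}(\overline\Omega),\qquad g_N\in C^{0,\alpha}(\partial\Omega).$$
We consider
$$\mathcal F(w)=\int_\Omega \big(F(x,Dw)-f\cdot w\big)\,dx+\int_{\partial\Omega}g_N\cdot w\,d\mathcal H^{n-1}.$$
In the Dirichlet problem, $g_N=0$ and admissible maps equal $g_D$ on $\partial\Omega$. In the Neumann problem, all maps are admissible and $\int_\Omega f=\int_{\partial\Omega}g_N$.

The integrand is $C^2$ in $z$, with $F_{zz}$ continuous on $\overline\Omega\times\mathbb R^{m\times n}$, and satisfies
$$F_{zz}(x,z)[\xi,\xi]\ge\nu\langle z\rangle^{p-2}|\xi|^2,\qquad |F(x,z)|\le\Lambda\langle z\rangle^q,\tag{1.1}$$
$$|F(x,z)-F(y,z)|\le\Lambda|x-y|^\alpha\langle z\rangle^q.\tag{1.2}$$
No upper growth bound on $F_{zz}$ is assumed. A *relaxed minimiser* minimises, among admissible $W^{1,p}$ maps,
$$\overline{\mathcal F}(w)=\inf\{\liminf_j\mathcal F(w_j):\ w_j\in W^{1,q}\text{ admissible},\ w_j\rightharpoonup w\text{ in }W^{1,p}\}.$$
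A boundary point is *regular* if $Du$ is Hölder continuous in a neighbourhood of it in $\overline\Omega$. Let $\Sigma_\partial(u)$ be the set of boundary points that are not regular.

### Previous results

For $(p,q)$-growth, the best result I know is due to Irving and Koch [IK, Theorems 1.12 and 1.13]. They prove $\mathcal H^{n-1}(\Sigma_\partial(u))=0$ for $q/p<1+\alpha/n$ under the following further assumptions:

- the integrand is radial, $F=F_0(x,|z|)$;
- $\alpha>1/2$ and $q<p+1$;
- $\Omega$ is $C^{1,1}$, and $F_z$ is also $\alpha$-Hölder in $x$;
- in the Dirichlet problem, $g_D=0$.

They leave inhomogeneous Dirichlet data as an open problem.

A threshold for $\alpha$ is already present under standard growth. Duzaar, Kristensen and Mingione [DKM] proved almost everywhere boundary regularity for elliptic systems when $\alpha>1/2$, with a low-dimension restriction if the coefficients depend on $u$. Kristensen and Mingione [KM] refined this and treated minimisers, again under lower bounds on the Hölder exponents. See also Beck [B]. The recent dimension estimate of [DKMS] for quasiconvex integrals concerns the interior and does not go below $n-1$.

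### New results

**Theorem 1.** *Assume (1.1) and (1.2), and consider either boundary problem. Suppose that*

*(a) $q<(1+\alpha/n)p$ and $u$ is a relaxed minimiser, or*

*(b) $q<np/(n-\alpha)$ and $u\in W^{1,q}$ minimises $\mathcal F$ among admissible $W^{1,q}$ maps.*

*Then there is $\delta=\delta(n,p,q,\alpha)>0$ such that*
$$\dim_{\mathcal H}\Sigma_\partial(u)\le n-1-\delta.$$
*In particular, $\mathcal H^{n-1}$-almost every boundary point is regular.*

This removes all the assumptions listed above and answers the question in [IK].

**Theorem 2.** *Let $q=p$, and replace $F(x,Dw)$ by $F(x,w,Dw)$. Assume that $F$ is $C^2$ in $z$ and satisfies (1.1), that $F_{zz}$ is bounded and uniformly continuous on $\overline\Omega\times\mathbb R^m\times\{|z|\le K\}$ for every $K$, and that*
$$|F(x,w,z)-F(y,w',z)|\le\Lambda\min\{1,|x-y|+|w-w'|\}^\alpha\langle z\rangle^p.$$
*Then every $W^{1,p}$ minimiser $u$ of either boundary problem satisfies $\dim_{\mathcal H}\Sigma_\partial(u)<n-1$.*

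**Theorem 3.** *Let $\mathcal A(x,w,z)$ be $C^1$ in $z$, with $\mathcal A_z$ uniformly continuous on $\overline\Omega\times\mathbb R^m\times\{|z|\le K\}$ for every $K$. Assume $\mathcal A_z\xi:\xi\ge\nu|\xi|^2$, $|\mathcal A_z|\le\Lambda$, $|\mathcal A|\le\Lambda\langle z\rangle$, and*
$$|\mathcal A(x,w,z)-\mathcal A(y,w',z)|\le\Lambda\min\{1,|x-y|+|w-w'|\}^\alpha\langle z\rangle.$$
*Then every weak solution $u\in g_D+W^{1,2}_0(\Omega)$ of $\operatorname{div}\mathcal A(x,u,Du)=0$ satisfies $\dim_{\mathcal H}\Sigma_\partial(u)<n-1$.*

Two remarks on scope. Our $\delta$ is small, so we do not improve the numerical bound of [IK, Corollary 1.11] in the radial, homogeneous cases where it is already below $n-1$. Also, our data classes are those of the $\varepsilon$-regularity theorem [IK, Theorem 1.9]. Their Theorem 1.13 is stated with mixed Besov–Hölder classes, which differ from these.

### Method

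Earlier proofs look for more than half a derivative of $Du$ in a whole neighbourhood of the boundary, and this forces a lower bound on $\alpha$. We instead pass from scale $r$ to scale $r^{1+\gamma}$, follow only cubes touching the boundary, and discard a polynomially small fraction of them.

Proposition A lowers the growth rate of the energy until it is slower than a prescribed small power of $1/r$. Losses that are polynomial in the energy then become harmless, and Proposition B gives decay of the oscillation of $Du$. A div–curl argument replaces the reflection that required radial structure in [IK]. Proposition C provides the $\varepsilon$-regularity step.

Several ingredients are borrowed. One-sided translations come from Savaré [S] and were used for $(p,q)$-growth in [K, IK]. Second differences are used in [IK], and the absorption argument in Section 7 follows [ELM, K]. The div–curl idea is that of Murat and Tartar. Blow-up and freezing of coefficients are classical; see [G].

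## 2. Notation and model solutions

Put $Q_r(x)=x+(-r,r)^n$, $Q_r^+(x)=Q_r(x)\cap\{x_n>0\}$, $\Gamma=\{x_n=0\}$ and $\Gamma_r(x)=Q_r(x)\cap\Gamma$. The centre is omitted when it is $0$. Subsets of $\Gamma$ are measured with $\mathcal H^{n-1}$. We write $\operatorname{av}_E$ for the average over $E$, and $\Delta_kw(x)=w(x+k)-w(x)$. Define
$$X_w(y,h)=\operatorname{av}_{Q_h^+(y)}\langle Dw\rangle^q,\qquad O_w(y,h)=\Big(\operatorname{av}_{x,\tilde x\in Q_h^+(y)}|Dw(x)-Dw(\tilde x)|^q\Big)^{1/q}.$$

Throughout, $q<np/(n-\alpha)$, so $q/p<1+\alpha<2$. Fix $\beta\in(0,\alpha)$ with
$$s:=\frac{np}{n-\beta}>q.$$
If $q<(1+\alpha/n)p$, we also take $\beta>n(q-p)/p$. Define $\vartheta\in(0,1]$ by $1/q=\vartheta/p+(1-\vartheta)/s$, and set $\tau=\vartheta/(2p)<1/2$.

Let $V(z)=\langle z\rangle^{(p-2)/2}z$. The standard equivalence $|V(z)-V(w)|^2\simeq(\langle z\rangle+\langle w\rangle)^{p-2}|z-w|^2$ gives
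$$|z-w|^p\le C|V(z)-V(w)|(\langle z\rangle+\langle w\rangle)^{p/2}.\tag{2.1}$$
By Cauchy–Schwarz and interpolation between $L^p$ and $L^s$, on any probability space,
$$\|\langle z_1\rangle\|_s,\ \|\langle z_2\rangle\|_s\le M\quad\Longrightarrow\quad\|z_1-z_2\|_q\le CM\Big(\int|V(z_1)-V(z_2)|^2\Big)^\tau.\tag{2.2}$$

Let $H(z)=\langle z\rangle^q-1$. It is convex, comparable to $|z|^2$ for $|z|\le1$, and comparable to $|z|^q$ for $|z|\ge1$. Hence $H(z+w)\le C(H(z)+H(w))$ and
$$c|V|^2\le H\le C\big(|V|^2+|V|^{2q/p}\big).\tag{2.3}$$
Since $H(z)/|z|$ increases with $|z|$,
$$\frac{H(z)}{|z|}|w|\le H(z)+H(w),\qquad \lambda|w|\le C(\lambda^2+H(w))\quad(0<\lambda\le1).\tag{2.4}$$

**Model solutions.** There are three types. In type I the domain is $U=Q_1$. In types D and N it is $U=Q_1^+$. Put $U_t=U\cap Q_t$. A *test function* is a map in $W^{1,q}(U)$ that vanishes outside some $Q_t$ with $t<1$, and in type D also has zero trace on $\Gamma_1$.

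Let $G(x,z)$, $x\in\overline U$, be $C^2$ in $z$ and satisfy, for some $\eta\in[0,1]$,
$$G(x,w)-G(x,z)-G_z(x,z):(w-z)\ge\nu|V(w)-V(z)|^2,\tag{G1}$$
$$|G(x,z)|\le\Lambda\langle z\rangle^q,\qquad |G(x,z)-G(y,z)|\le\eta|x-y|^\alpha\langle z\rangle^q.\tag{G2}$$
The Hessian bound in (1.1) implies (G1), with a different $\nu$.

A *model solution with parameter $\eta$* is a map $v\in W^{1,q}(U)$, with zero trace on $\Gamma_1$ in type D, such that
$$\int_UG_z(x,Dv):D\varphi=0\quad\text{for all test functions }\varphi.$$

Convexity and growth give $|G_z|\le C\langle z\rangle^{q-1}$ and $G\ge c\langle z\rangle^p-C$. In particular, the bounds
$$|G(x,z)|+|G_z(x,z)||w|\le C\big(\lambda^2+H(z)+H(w)\big),\qquad G(x,z)\ge c|V(z)|^2-C\lambda^2\tag{2.5}$$
always hold with $\lambda=1$.

For a model solution we write
$$\sigma=G_z(x,Dv),\qquad W=G(x,Dv),\qquad Z=V(Dv),\qquad X=\int_U\langle Dv\rangle^q\ge1.$$
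We extend $Z$ by zero to $Q_1$ in both boundary types. Constants in Sections 3 and 4 depend only on $n,m,p,q,\alpha,\nu,\Lambda$ and the constants in (2.5).

## 3. Energy on boundary cubes

**Lemma 4.** *Let $v$ be a model solution, and let (2.5) hold for some $\lambda\in(0,1]$. For $1/2\le t<t'\le1$ and $|k|\le(t'-t)/4$,*
$$\int_{Q_t}|\Delta_kZ|^2\le\frac{C|k|}{t'-t}\int_{U_{t'}}\big(\lambda^2+H(Dv)\big)+C\eta|k|^\alpha\int_{U_{t'}}\langle Dv\rangle^q.$$

*Proof.* In type D, extend $v$ by zero and $G$ evenly in $x_n$. By (G1) and (G2),
$$\nu|Z(y)-Z(x)|^2\le W(y)-W(x)-\sigma(x):(Dv(y)-Dv(x))+\eta|x-y|^\alpha\langle Dv(y)\rangle^q.\tag{3.1}$$

Take a smooth cut-off $0\le\phi\le1$, equal to $1$ on $Q_{t+(t'-t)/4}$ and supported in $Q_{(t+t')/2}$, with $|D\phi|\le C/(t'-t)$. By a change of variables, it suffices to bound $\int_{Q_1}\phi|\Delta_kZ|^2$ for one of $k$ and $-k$. Choose the sign so that $k_n\le0$ in type D and $k_n\ge0$ in type N. Then $\phi\Delta_kv$ is a test function. Integrating (3.1) with $y=x+k$ and using the equation gives
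$$\nu\int_U\phi|\Delta_kZ|^2\le\int_U\phi\,\Delta_kW+\int_U\sigma:(\Delta_kv\otimes D\phi)+C\eta|k|^\alpha\int_{U_{t'}}\langle Dv\rangle^q.\tag{3.2}$$

Let $\mathcal R=\frac{|k|}{t'-t}\int_{U_{t'}}(\lambda^2+H(Dv))$. Jensen's inequality gives $H(\Delta_kv/|k|)\le\int_0^1H(Dv(x+\ell k))\,d\ell$. So by (2.5) the middle term on the right of (3.2) is at most $C\mathcal R$.

In the first term, move the translation onto $\phi$. This gives $\int_UW\Delta_{-k}\phi\le C\mathcal R$, plus a strip term in types D and N.

In type D the strip term is
$$\int_{\{k_n<x_n<0\}}\phi(x-k)G(x,0)\le C\lambda^2|k|\le C\mathcal R.$$
Since $\Delta_kZ=0$ on $\{x_n<0\}$, this case is complete.

In type N the strip term is
$$-\int_{\{0<x_n<k_n\}}\phi(x-k)W\le C\lambda^2|k|-c\int_{\{0<x_n<k_n\}}\phi(x-k)|Z|^2.$$
The last integral equals $\int_{\{x_n<0\}}\phi|\Delta_kZ|^2$. Moving it to the left finishes the proof. ∎

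We use the fractional Sobolev inequality on a cube or half-cube $Q$ of half-side $h$:
$$\big(\operatorname{av}_Q|Z|^{2s/p}\big)^{p/s}\le C\operatorname{av}_Q|Z|^2+Ch^{\beta-n}\int_Q\int_Q\frac{|Z(x)-Z(y)|^2}{|x-y|^{n+\beta}}.\tag{3.3}$$
Take $Q=U_t$. Estimate the part $|x-y|\le(t'-t)/4$ by Lemma 4 with $\lambda=1$, and the rest by the $L^2$ norm of $Z$. Since $\beta<\alpha$, we obtain
$$\|\langle Dv\rangle\|_{L^s(U_t)}^p\le\frac C{t'-t}\int_{U_{t'}}\langle Dv\rangle^q.\tag{3.4}$$

Put $M(y,h)=\big(\operatorname{av}_{Q_h^+(y)}\langle Dv\rangle^s\big)^{1/s}$.

**Proposition A.** *There is $h_0>0$ such that every model solution of type D or N with $\eta\le h\le h_0$ satisfies $\int_{\Gamma_{1/2}}M(y,h)^p\,dy\le CX$. In particular,*
$$\int_{\Gamma_{1/2}}X_v(y,h)^{p/q}\,dy\le CX.\tag{A}$$

*Proof.* For $|k|\le2\sqrt n\,h$, Lemma 4 gives
$$\int_{Q_{3/4}}|\Delta_kZ|^2\le Ch^{1-\alpha}|k|^\alpha X.$$
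Take $k=he_n$. Because $Z=0$ below $\Gamma$, this yields $\int_{U_{3/4}\cap\{x_n<h\}}|Z|^2\le ChX$. Now apply (3.3) on $Q_h^+(y)$ and integrate in $y$. By Fubini,
$$\int_{\Gamma_{1/2}}M(y,h)^p\,dy\le CX+Ch^{\beta-1}\int_{|k|\le2\sqrt nh}\frac{h^{1-\alpha}|k|^\alpha X}{|k|^{n+\beta}}\,dk\le CX.\qquad∎$$

## 4. Oscillation on boundary cubes

Set
$$\omega=\alpha\tau,\qquad d=1-q/s,\qquad\kappa=\tau\omega/4,\qquad a=\tau\kappa d/9.$$
These positive numbers depend only on $n,p,q,\alpha$. They satisfy $2\kappa\le\omega/4$, $4a\le\omega/4$ and $a\le1/(4q)$.

**Proposition B.** *For all sufficiently small $h$, every model solution of type D or N with $\eta\le h^2$ and $X\le h^{-a}$ satisfies*
$$\big|\{y\in\Gamma_{1/4}:O_v(y,h)>Ch^a\}\big|\le Ch^a.\tag{B}$$

*Proof.* **Step 1: tangential differences.** Let $k\perp e_n$ be small. By (2.2), (3.4) and Lemma 4,
$$\|\Delta_kDv\|_{L^q(U_{3/4})}\le CX^{1/p+\tau}|k|^\omega.$$
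Inequality (3.2) holds for both $k$ and $-k$. Use it with a fixed cut-off equal to $1$ on $Q_{3/5}$ and supported in $Q_{7/10}$, and add the two inequalities:
$$\nu\int_{U_{3/5}}|\Delta_kZ|^2\le\int_UW(\Delta_k\phi+\Delta_{-k}\phi)+\int_U\sigma:\big((\Delta_kv+\Delta_{-k}v)\otimes D\phi\big)+C\eta X.$$
The first term is at most $C|k|^2X$. For the second, use $\|\sigma\|_{q'}\le CX^{1/q'}$ and
$$(\Delta_kv+\Delta_{-k}v)(x)=\int_0^1(\Delta_kDv)(x+(t-1)k)\,k\,dt.$$
It follows that
$$\int_{U_{3/5}}|\Delta_kZ|^2\le CX^3\big(|k|^{1+\omega}+\eta\big).\tag{4.1}$$

**Step 2: thin slabs.** Put $L=h^{-\kappa}$ and $\ell=Lh$. For $y\in\Gamma_{1/2}$ let $S=\Gamma_\ell(y)\times(0,h)$. Then
$$\big(\operatorname{av}_S\langle Dv\rangle^s\big)^{1/s}\le N:=L^{1/s}M(y,\ell).$$
By translating and rescaling a fixed function, choose a smooth probability density $\psi(x')$ supported in $\Gamma_\ell(y)$ such that $\psi\ge c\ell^{1-n}$ on $\Gamma_{\ell/2}(y)$ and $\psi+\ell|D\psi|\le C\ell^{1-n}$. Let $\mu$ be the probability measure $h^{-1}\psi(x')\,dx$ on $S$. Define the full and the tangential oscillation by
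$$J(y)=\iint|Z(x)-Z(\tilde x)|^2\,d\mu\,d\mu,\qquad T(y)=\iint|Z(x',x_n)-Z(\tilde x',x_n)|^2\psi(\tilde x')\,d\tilde x'\,d\mu(x).$$
By Fubini and (4.1),
$$\int_{\Gamma_{1/2}}T\le Ch^{-1}X^3(\ell^{1+\omega}+\eta)\le Ch^{\omega-2\kappa-3a}.\tag{4.2}$$

We claim that
$$J(y)\le CM(y,\ell)^q\big(L^{-d}+LT(y)^\tau+L\eta\big).\tag{4.3}$$
For $0<t<h$, put
$$A(t)=\int\psi\,Dv(x',t)\,dx',\qquad B(t)=\int\psi\,\sigma(x',t)\,dx',$$
and let $\bar A,\bar B$ be their averages in $t$. Integrate (3.1) against $\mu\otimes\mu$. The terms containing $W$ cancel, and we get
$$\nu J\le\int\sigma:(Dv-A(x_n))\,d\mu+\operatorname{av}_{(0,h)}\big[(B-\bar B):(A-\bar A)\big]+C\eta N^q.\tag{4.4}$$
By Hölder's inequality, Jensen's inequality and (2.2), the first term is at most $CN^qT^\tau$.

We treat the second term column by column. For $i<n$, integration by parts gives
$$A_i'(t)=-\int\partial_i\psi\;\partial_nv(x',t)\,dx'.$$
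For the last column, $\operatorname{div}\sigma=0$ gives
$$B_n'(t)=\sum_{i<n}\int\partial_i\psi\;\sigma_i(x',t)\,dx'.$$
Both identities hold in distributions on $(0,h)$. Consequently
$$\operatorname{osc}A_i\le CL^{-1}N\quad(i<n),\qquad\operatorname{osc}B_n\le CL^{-1}N^{q-1}.$$
Also $\operatorname{av}|A|\le CN$ and $\operatorname{av}|B|\le CN^{q-1}$. In each column, therefore, one factor gains $L^{-1}$, and the second term of (4.4) is at most $CL^{-1}N^q$. Since $N^q=L^{1-d}M(y,\ell)^q$, this proves (4.3).

**Step 3: discarding bad slabs.** By Proposition A at scale $\ell$, (4.2) and Chebyshev's inequality, all $y\in\Gamma_{1/2}$ outside a set of measure $Ch^a$ satisfy
$$M(y,\ell)^p\le h^{-2a},\qquad T(y)\le h^{\omega/2}.$$
For such $y$ we have $LT^\tau\le h^\kappa$. As $q<2p$, (4.3) gives $J(y)\le Ch^{\kappa d-4a}$.

Let $R(\zeta)=\operatorname{av}_{x,\tilde x\in Q_h^+(\zeta)}|Z(x)-Z(\tilde x)|^2$ and $\bar Z=\int Z\,d\mu$. We have $R(\zeta)\le2\operatorname{av}_{Q_h^+(\zeta)}|Z-\bar Z|^2$ and $h\le\ell/4$. So Fubini gives
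$$\operatorname{av}_{\Gamma_{\ell/4}(y)}R\le C\int|Z-\bar Z|^2\,d\mu\le CJ(y).$$
For each non-exceptional $y$, the set $\{R>h^{\kappa d-5a}\}$ therefore occupies a fraction at most $Ch^a$ of $\Gamma_{\ell/4}(y)$. Integrating this fraction over $y\in\Gamma_{1/2}$ yields
$$|\{\zeta\in\Gamma_{1/4}:R(\zeta)>h^{\kappa d-5a}\}|\le Ch^a.$$
By Proposition A, $M(\zeta,h)\le h^{-2a}$ outside another set of measure $Ch^a$. At all remaining points, (2.2) gives
$$O_v(\zeta,h)\le CM(\zeta,h)R(\zeta)^\tau\le Ch^{-2a+9a-5a\tau}\le Ch^a.\qquad∎$$

## 5. Decay of a small excess

Call a family of model solutions *tame* if $\nu,\Lambda$ are common to the family and the functions $G_{zz}(x,\cdot)$ are bounded and equicontinuous on bounded sets, uniformly in $x$ and over the family.

**Proposition C.** *Given a tame family and $K\ge1$, there is $C_*$ with the following property. For every $\theta\in(0,1/4)$ there is $\varepsilon>0$ such that, if $v$ belongs to the family and*
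$$|A|\le K,\qquad\operatorname{av}_UH(Dv-A)\le\lambda^2,\qquad0<\lambda\le\varepsilon,\qquad\eta\le\varepsilon\lambda^2,$$
*then some matrix $A'$ satisfies*
$$|A'-A|\le C_*\lambda,\qquad\operatorname{av}_{U_\theta}H(Dv-A')\le C_*\theta^2\lambda^2.\tag{C}$$

*Proof.* Constants may depend on $K$ and the family, but not on $\theta$.

**Step 1: shifting.** On bounded sets of $z$, the function $G(x,\cdot)-G(0,\cdot)$ is $O(\eta)$ and has bounded Hessian. By Taylor's formula,
$$|G_z(x,z)-G_z(0,z)|\le C\sqrt\eta\qquad(|z|\le K+2).\tag{5.1}$$
For $|A|\le K+1$, put
$$\tilde G(x,z)=G(x,A+z)-G(x,A)-G_z(0,A):z.$$
This integrand satisfies (G1) and (G2) with new constants and parameter $C\eta$. Moreover $\tilde G(x,0)=0$, and
$$|\tilde G_z(x,z)|\le C\frac{H(z)}{|z|}+C\lambda,\qquad\tilde G(x,z)\ge c|V(z)|^2-C\lambda|z|.$$
Hence $\tilde G$ satisfies (2.5) with the present small $\lambda$. For the upper bounds use (2.4). For the lower bound treat $|z|\le1$ and $|z|>1$ separately. In particular,
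$$\lambda^{-1}\big(|z|+|\tilde G_z(x,z)|\big)\le C\big(1+\lambda^{-2}H(z)\big).\tag{5.2}$$
For the given $A$, it follows that $\int_U\big(|Dv-A|+|\sigma-G_z(0,A)|\big)\le C\lambda$.

**Step 2: compatibility with the boundary condition.** In type D, apply the trace and Poincaré inequalities to $v-Ax$, whose trace on $\Gamma_1$ is $-Ax$. They give $|Ae_i|\le C\lambda$ for $i<n$. Replace these columns of $A$ by zero.

In type N, test the equation with a fixed cut-off times constant vectors. This gives $|G_z(0,A)e_n|\le C\lambda$. Let $\hat A$ minimise $G(0,\cdot)$ on $A+\mathbb R^m\otimes e_n$. Then $G_z(0,\hat A)e_n=0$, and (G1) gives
$$|V(\hat A)-V(A)|^2\le C\lambda|\hat A-A|.$$
For small $\lambda$ this implies $|\hat A-A|\le C\lambda$. Replace $A$ by $\hat A$.

In every type, $A$ has changed by at most $C\lambda$, we have $\int_UH(Dv-A)\le C\lambda^2$, and $v-Ax$ is a model solution of the same type for $\tilde G$.

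**Step 3: compactness.** Suppose that for some $\theta$ no $\varepsilon$ works. We obtain counterexamples $v_j,G_j,A_j$ of a fixed type, with $\lambda_j\to0$ and $\eta_j/\lambda_j^2\to0$. Modify $A_j$ as in Step 2 and put
$$w_j=\frac{v_j-A_jx}{\lambda_j},\qquad Z_j=\frac{V(\lambda_jDw_j)}{\lambda_j}.$$
In types I and N, subtract from $w_j$ its mean over $U_{1/2}$.

By Lemma 4 applied to $\tilde G_j$, the sequence $Z_j$ is bounded in $W^{\beta/2,2}(U_{1/2})$. It is therefore bounded in $L^{2s/p}$, and a subsequence converges almost everywhere. Since $V$ is a homeomorphism with $V(z)=z+o(|z|)$, the gradients $Dw_j$ have the same pointwise limit.

By (2.3), $\lambda_j^{-2}H(\lambda_jDw_j)$ is bounded in $L^{s/q}(U_{1/2})$, hence equi-integrable. By (5.2), so are $Dw_j$ and $\lambda_j^{-1}\tilde G_{j,z}(x,\lambda_jDw_j)$. Thus $w_j\to w$ in $W^{1,1}(U_{1/2})$, with $\|Dw\|_2\le C$.

We may assume $G_{j,zz}(0,A_j)\to\mathbb B$, where $c|\xi|^2\le\mathbb B\xi:\xi$ and $|\mathbb B|\le C$. By tameness and (5.1),
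$$\lambda_j^{-1}\tilde G_{j,z}(x,\lambda_jDw_j)\to\mathbb BDw$$
almost everywhere, and hence in $L^1$. So $\operatorname{div}(\mathbb BDw)=0$ in $U_{1/2}$, with the homogeneous Dirichlet or conormal condition on $\Gamma_{1/2}$ in types D and N. The classical estimate for constant coefficients gives
$$\sup_{U_{1/4}}\big(|Dw|+|D^2w|\big)\le C.$$
With $A_j'=A_j+\lambda_jDw(0)$, Vitali's theorem yields
$$\lambda_j^{-2}\operatorname{av}_{U_\theta}H(Dv_j-A_j')\to\frac q2\operatorname{av}_{U_\theta}|Dw-Dw(0)|^2\le C\theta^2.$$
This is a contradiction if $C_*$ was chosen large enough. ∎

## 6. A criterion for boundary regularity

Let $u\in W^{1,q}(Q_R^+)$. Call $(x,r)$ *admissible* if $x\in\overline{Q^+_{R/2}}$, $r$ is below a fixed small radius, and either $x\in\Gamma$ or $x_n\ge r$. Put
$$u_{x,r}(y)=\frac2r\,u\Big(x+\frac r2y\Big),$$
defined on $U=Q_1^+$ in the first case and on $U=Q_1$ in the second.

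Call $u$ *approximable* if there are $b_0\in(1,2)$, $\gamma_0\in(q/p-1,1)$ and a tame family with the following property. Whenever $(x,r)$ is admissible and $X_u(x,r)\le r^{-b_0}$, the family contains a model solution $v$ on $U$ with
$$\eta\le Cr^{\gamma_0},\qquad\int_U|Dv-Du_{x,r}|^q\le Cr^{\gamma_0}X_u(x,r).\tag{6.1}$$
In particular, the energy of $v$ satisfies $X\le CX_u(x,r)$.

**Theorem 5.** *If $u$ is approximable, the non-regular points of $\Gamma_{R/4}$ have Hausdorff dimension at most $n-1-\delta$, where $\delta=\delta(n,p,q,\alpha,b_0,\gamma_0)>0$.*

The proof uses the approximating family only through (A), (B) and (C).

*Proof.* For $b>0$ put
$$P(b)=\{x\in\Gamma_{R/4}:r^bX_u(x,r)\to0\text{ as }r\to0\}.$$
By the density theorem for integrable functions [EG, §2.4.3], $\mathcal H^{n-b_0}(\Gamma_{R/4}\setminus P(b_0))=0$.

**Step 1: a covering argument.** Let $Y$ be $X_u$ or $O_u$, and let $b,\gamma>0$, $\epsilon\in(0,1]$, $\xi\in\mathbb R$. Suppose that for $x\in\Gamma_{R/4}$, all small $r$, and $\rho=r^{1+\gamma}$,
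$$X_u(x,r)\le r^{-b}\ \Longrightarrow\ |\{y\in\Gamma_{r/8}(x):Y(y,\rho)>C_1\rho^\xi\}|\le Cr^{n-1}\rho^\epsilon.\tag{6.2}$$
We claim that $\limsup_{\rho\to0}\rho^{-\xi}Y(x,\rho)<\infty$ for all $x\in P(b)$ outside a set of dimension at most $n-1-\epsilon$.

Take $\rho=2^{-j}$. Cover $\Gamma_{R/4}$ by at most $Cr^{1-n}$ sets $\Gamma_{r/16}(x_i)$ with $x_i\in\Gamma_{R/4}$, and keep those with $X_u(x_i,r)\le r^{-b}$. Let $E_j$ consist of the points $x$ in the kept sets for which $Y(x,\rho/2)>4^nC_1\rho^\xi$.

If $y\in\Gamma_{\rho/2}(x)$, then $Q^+_{\rho/2}(x)\subset Q_\rho^+(y)$, so $Y(x,\rho/2)\le4^nY(y,\rho)$. By (6.2), the union of the sets $\Gamma_{\rho/2}(x)$ with $x\in E_j$ has measure at most $C\rho^\epsilon$. Thus $E_j$ is covered by $C\rho^{\epsilon-(n-1)}$ cubes of half-side $\rho$. Summing over $j$ shows that $\dim_{\mathcal H}\limsup_jE_j\le n-1-\epsilon$.

If $x\in P(b)$ and $j$ is large, every covering set containing $x$ is kept, because $X_u(x_i,r)\le2^nX_u(x,2r)$. This proves the claim along dyadic radii, and hence along all radii.

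We also record a consequence of (6.1). For $x\in\Gamma$, radius $\rho$ for $u$ corresponds to radius $h=2r^\gamma$ for $u_{x,r}$. The error $\mathcal D(y)=\operatorname{av}_{Q_h^+(y)}|Dv-Du_{x,r}|^q$ satisfies
$$\int_{\Gamma_{1/2}}\mathcal D\le Ch^{-1}r^{\gamma_0}X_u(x,r).\tag{6.3}$$

**Step 2: lowering the growth of the energy.** Choose $\gamma$ with $q/p-1<\gamma<\gamma_0$, and then $\chi_1,\chi_2$ with
$$\frac q{p(1+\gamma)}<\chi_1<\chi_2<1.$$
Let $b\le b_0$ and $X_u(x,r)\le r^{-b}$. For small $r$ we have $\eta\le h$. By (A), (6.3) and $\mathcal D^{p/q}\le1+\mathcal D$,
$$\operatorname{av}_{y\in\Gamma_{r/8}(x)}X_u(y,\rho)^{p/q}\le Cr^{-b}.$$
Chebyshev's inequality gives (6.2) for $Y=X_u$, with
$$\xi=-\chi_1b,\qquad\epsilon=\min\Big\{1,\ b\Big(\frac{p\chi_1}q-\frac1{1+\gamma}\Big)\Big\}>0.$$
By Step 1, $\dim_{\mathcal H}\big(P(b)\setminus P(\chi_2b)\big)\le n-1-\epsilon$. Start at $b_0$ and repeat finitely many times. For every $b>0$ we obtain
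$$\dim_{\mathcal H}\big(\Gamma_{R/4}\setminus P(b)\big)\le n-1-\delta_b,\qquad\delta_b=\delta_b(p,q,b_0,\gamma_0)>0.\tag{6.4}$$

**Step 3: decay of the oscillation.** Now take $\gamma=\gamma_0/3$ and $b=a\gamma/2$. If $X_u(x,r)\le r^{-b}$ and $r$ is small, then $\eta\le h^2$ and $X\le h^{-a}$. So (B) applies.

By (6.3), $\int_{\Gamma_{1/2}}\mathcal D\le Ch$. Hence $\mathcal D\le h^{1/2}$ outside a set of measure $Ch^{1/2}$. Since $O_{u_{x,r}}\le O_v+2\mathcal D^{1/q}$ and $a\le1/(4q)$, we obtain (6.2) for $Y=O_u$ with
$$\xi=\epsilon=\frac{a\gamma}{1+\gamma}.$$
Combine Step 1 with (6.4). For all $x_0\in\Gamma_{R/4}$ outside a set of dimension at most $n-1-\delta$, we have $O_u(x_0,\rho)\le C(x_0)\rho^\xi$ for small $\rho$. Summing over dyadic radii, the averages of $Du$ converge to a matrix $A_0$, and
$$\operatorname{av}_{Q_\rho^+(x_0)}|Du-A_0|^q\to0.\tag{6.5}$$

**Step 4: (6.5) implies regularity.** Put $K=|A_0|+3$, $\gamma_1=\gamma_0/(2q)$ and
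$$E(x,r,A)=\operatorname{av}_{Q_r^+(x)}H(Du-A)+r^{\gamma_1}.$$
Suppose that $(x,r)$ is admissible, $|A|\le K$, and $E=E(x,r,A)$ is small. Then $r$ is small and $X_u(x,r)\le C$, so (6.1) is available. Since $H(z)\le C(|z|+|z|^q)$,
$$\eta+\int_UH(Dv-Du_{x,r})\le Cr^{2\gamma_1}\le CE^2.$$
Apply (C) with $\lambda^2=CE$. It gives $A'$ with $|A'-A|\le CE^{1/2}$ and
$$E(x,\theta r/2,A')\le\big(C\theta^2+\theta^{\gamma_1}+C\theta^{-n}E\big)E.$$
Fix $\theta$ small, and then require $E$ to be small. The right side is then at most $E/4$.

We can iterate, because the changes in $A$ are bounded by a geometric series. Thus there are $\varepsilon_1,\gamma_2>0$ such that, if $|A|\le K-1$ and $E(x,r,A)\le\varepsilon_1$, then for each $\rho\le r$ some $A_\rho$ satisfies
$$|A_\rho-A|\le1,\qquad E(x,\rho,A_\rho)\le C(\rho/r)^{\gamma_2}E(x,r,A).\tag{6.6}$$

By (6.5), we can fix $r$ so that $E(y,r,A_0)$ is as small as we wish for all $y\in\Gamma_r(x_0)$. Then (6.6) holds at all these $y$.

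Let $x=y+te_n$ with $0<t<r/2$. For $t\le\rho\le r/2$, we use the inclusion $Q_\rho^+(x)\subset Q_{2\rho}^+(y)$. At $\rho=t$ it supplies the hypotheses of (6.6) for the admissible pair $(x,t)$, and this handles $\rho<t$. Altogether, using (2.4),
$$\inf_A\operatorname{av}_{Q_\rho^+(x)}|Du-A|\le C(\rho/r)^{\gamma_2/2}$$
for all $x$ near $x_0$ and all $\rho\le r/2$. By Campanato's characterisation [G, Theorem 2.9], $Du$ is Hölder continuous up to $\Gamma$ near $x_0$. ∎

## 7. Proofs of Theorems 1–3

### Flattening and absorbing the data

Near a boundary point, after a rigid motion, $\Omega$ is the image of $Q_R^+$ under $\Phi(y)=(y',y_n+\zeta(y'))$. Here $\zeta\in C^{1,\alpha}$ and $\det D\Phi=1$. Let $g=g_D$ in the Dirichlet problem and $g=0$ in the Neumann problem. Put
$$\tilde u=(u-g)\circ\Phi,\qquad\tilde f=f\circ\Phi,\qquad\tilde g=(g_N\circ\Phi)\sqrt{1+|D\zeta|^2}.$$

Let $P_0$ be the gradient of the Newtonian potential of $\tilde f1_{Q_R^+}$, with the sign chosen so that $\operatorname{div}P_0=\tilde f$. By the Calderón–Zygmund and Morrey theorems, $P_0\in C^{0,\alpha}$. Set
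$$P(y)=P_0(y)-\big(\tilde g(y')+P_0(y',0)e_n\big)\otimes e_n.$$
Then $P\in C^{0,\alpha}$, $\operatorname{div}P=\tilde f$, and $Pe_n=-\tilde g$ on $\Gamma_R$. So for $\varphi$ vanishing near $\partial Q_R$,
$$\int_{Q_R^+}P:D\varphi=-\int_{Q_R^+}\tilde f\cdot\varphi+\int_{\Gamma_R}\tilde g\cdot\varphi.$$
A minimiser $u$ therefore gives a local minimiser $\tilde u$ for the integrand
$$G(y,z)=F\big(\Phi(y),\,zD\Phi(y)^{-1}+Dg(\Phi(y))\big)+P(y):z,$$
with zero or free boundary values on $\Gamma_R$.

Since $|F_z|\le C\langle z\rangle^{q-1}$, the integrand $G$ satisfies (1.1) and (1.2) with new constants, and $G_{zz}$ is continuous. The same substitution, with $w+g\circ\Phi$ in the middle variable, preserves the hypotheses of Theorem 2. It also preserves those of Theorem 3, where the transformed field is multiplied on the right by $D\Phi^{-T}$.

Regular points and Hausdorff dimension are preserved by this transformation. Finitely many sets $\Phi(\Gamma_{R/4})$ cover $\partial\Omega$. It therefore suffices to treat $\tilde u$.

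### Proof of Theorem 1(b)

The map $v=\tilde u_{x,r}$ is itself a model solution for $G(x+ry/2,z)$, with $\eta=Cr^\alpha$. These solutions form a tame family. Thus $\tilde u$ is approximable with $b_0=3/2$ and $\gamma_0=\alpha>q/p-1$. Apply Theorem 5. ∎

### Proof of Theorem 1(a)

We reduce to (b). For a model solution, interpolation and (3.4) give
$$\int_{U_t}\langle Dv\rangle^q\le\Big(\int_U\langle Dv\rangle^p\Big)^{q\vartheta/p}\Big(\frac C{t'-t}\int_{U_{t'}}\langle Dv\rangle^q\Big)^{q(1-\vartheta)/p}.$$
The last exponent equals $n(q-p)/(p\beta)<1$. Young's inequality and the standard iteration lemma [G, Lemma 6.1] give, for some $N_0=N_0(n,p,q,\alpha)$,
$$\int_{U_{1/2}}\langle Dv\rangle^q\le C\Big(\int_U\langle Dv\rangle^p\Big)^{N_0}.\tag{7.1}$$

Let $I$ be the infimum of $\mathcal F$ over admissible $W^{1,q}$ maps. By the definition of the relaxation, $\overline{\mathcal F}(u)=I$. By Rellich's theorem, there are admissible $w_j\in W^{1,q}$ with $w_j\to u$ in $L^p$ and $\mathcal F(w_j)\to I$.

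Let $u_j$ minimise $\mathcal F(w)+j^{-1}\int_\Omega\langle Dw\rangle^q$ among admissible $W^{1,q}$ maps. Then $\mathcal F(u_j)\to I$. By coercivity, $Du_j$ and $Dw_j$ are bounded in $L^p$. Strong convexity at the midpoint gives
$$c\int_\Omega|V(Du_j)-V(Dw_j)|^2\le\tfrac12\mathcal F(u_j)+\tfrac12\mathcal F(w_j)-I\to0.$$
By (2.1), $Du_j-Dw_j\to0$ in $L^p$, so $Du_j\rightharpoonup Du$.

The regularised integrands satisfy (1.1) and (1.2) uniformly in $j$. Apply (7.1) on a fixed finite cover of $\overline\Omega$ by small interior cubes and flattened boundary cubes. It shows that $Du_j$ is bounded in $L^q(\Omega)$, so $u\in W^{1,q}(\Omega)$. Lower semicontinuity gives $\mathcal F(u)\le\lim\mathcal F(w_j)=I$. Hence (b) applies. ∎

### Proof of Theorem 2

Write $u$ for $\tilde u$. After adding a constant, $G(y,w,z)\simeq\langle z\rangle^p$. Fix $1<b_0<\min\{p,2\}$. Let $(x,r)$ be admissible, with $X_0:=X_u(x,r)\le r^{-b_0}$. Put
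$$B=Q_{r/2}^+(x),\qquad u_0=\operatorname{av}_Bu,\qquad G_0(z)=G(x,u_0,z).$$
Let $v$ minimise $\int_BG_0(Dv)$ subject to $v=u$ on $\partial B$. In the Neumann case, leave $v$ free on $\Gamma$. After rescaling, these maps form a tame family with $\eta=0$.

We use the classical local and global higher integrability for minimisers of integrands comparable to $\langle z\rangle^p$ [G, Chapter 6]. For all $t>1$ close enough to $1$, it gives
$$\operatorname{av}_B\langle Dv\rangle^{pt}\le C\operatorname{av}_B\langle Du\rangle^{pt}\le CX_0^t.\tag{7.2}$$
The Neumann case reduces to the case of a full cube, because the even reflection of a minimiser minimises the reflected functional. Choose $t$ so that its conjugate exponent satisfies $\alpha t'\ge1$.

Put $\mathfrak m=\min\{1,r+|u-u_0|+|v-u_0|\}$. Poincaré's inequality gives $\operatorname{av}_B\mathfrak m\le CrX_0^{1/p}$. By (G1), the minimality of $v$ and $u$, Hölder's inequality and (7.2),
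$$\begin{aligned}c\operatorname{av}_B|V(Du)-V(Dv)|^2&\le\operatorname{av}_B\big(G_0(Du)-G_0(Dv)\big)\\&\le\operatorname{av}_B\big(G_0(Du)-G(y,u,Du)\big)+\operatorname{av}_B\big(G(y,v,Dv)-G_0(Dv)\big)\\&\le C\operatorname{av}_B\,\mathfrak m^\alpha\big(\langle Du\rangle^p+\langle Dv\rangle^p\big)\\&\le CX_0\,r^{(1-b_0/p)/t'}.\end{aligned}$$
By (2.1), this gives (6.1) with $\gamma_0=(1-b_0/p)/(2t')$. As $\gamma_0>0=q/p-1$, Theorem 5 applies. ∎

### Proof of Theorem 3

Take $p=q=2$ and keep the preceding notation, with $\mathcal A$ now denoting the transformed field. Let $\mathcal A_0(z)=\mathcal A(x,u_0,z)$, and let $v\in u+W_0^{1,2}(B)$ solve $\operatorname{div}\mathcal A_0(Dv)=0$.

The bound for $Du$ in (7.2) also holds for weak solutions, by the Caccioppoli inequality and Gehring's lemma. Testing both equations with $u-v$ gives
$$\operatorname{av}_B|Du-Dv|^2\le C\operatorname{av}_B\min\{1,r+|u-u_0|\}^{2\alpha}\langle Du\rangle^2\le CX_0\,r^{(1-b_0/2)/t'}.$$
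This is (6.1) with $\eta=0$. It remains to verify (A), (B) and (C) for the rescaled maps $v$.

The classical difference quotient estimate gives
$$\int_{U_{3/4}}|D^2v|^2\le C\int_U|Dv-A|^2.\tag{7.3}$$
Here $A$ is arbitrary in the interior, and $Ae_i=0$ for $i<n$ at the boundary. In the boundary case, tangential differences control $D\partial_iv$ for $i<n$, and the equation then gives $|\partial_n^2v|\le C\sum_{i<n}|D\partial_iv|$.

Take $A=0$ in (7.3). The trace inequality on horizontal planes gives (A). Poincaré's inequality gives $\int_{\Gamma_{1/2}}O_v(y,h)^2\,dy\le ChX$, which implies (B) because $a\le1/4$.

For (C), follow the proof of Proposition C, modifying $A_j$ as in type D at the boundary. By (7.3), $w_j$ is bounded in $W^{2,2}(U_{3/4})$. Along a subsequence, $Dw_j\to Dw$ in $L^2$ and almost everywhere. The frozen fields $\mathcal A_j$ have uniformly bounded, locally equicontinuous derivatives, so along a further subsequence
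$$\lambda_j^{-1}\big(\mathcal A_j(A_j+\lambda_jDw_j)-\mathcal A_j(A_j)\big)\to\mathbb BDw\quad\text{in }L^2,$$
where $\mathbb B$ is a constant elliptic tensor. The linear estimate used in Proposition C does not require $\mathbb B$ to be symmetric, so (C) follows.

The proof of Theorem 5 now applies. ∎
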